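# Continuous invariants classify generic area-preserving homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Roux, Seyfaddini and Viterbo call two Hamiltonian homeomorphisms weakly conjugate if no continuous conjugacy invariant tells them apart. We prove that, on a closed surface of positive genus, two generic Hamiltonian homeomorphisms which are weakly conjugate are conjugate by an area-preserving homeomorphism. On a residual set, the conjugacy problem is therefore solved by countably many continuous real-valued functions. The proof combines Floer continuation maps with Nielsen–Thurston theory.

## 1. Introduction and main results

The purpose of this paper is to show that a typical area-preserving homeomorphism can be reconstructed from its continuous conjugacy invariants.

Throughout, $(\Sigma,\omega)$ is a closed connected surface **of genus at least one** and of area $1$, and $\mu$ is the area measure. Let $\mathcal G$ be the group of area-preserving homeomorphisms isotopic to the identity. Let $\mathcal H=\overline{\mathrm{Ham}}(\Sigma,\omega)\subset\mathcal G$ be the group of Hamiltonian homeomorphisms. Both carry the $C^0$ topology. A property is *generic* if it holds on a dense $G_\delta$ subset of $\mathcal H$.

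### 1.1 Weak conjugacy and the classification problem

Glasner and Weiss [GW] showed that the orientation-preserving homeomorphisms of an even-dimensional sphere have a dense conjugacy class. Every continuous conjugacy invariant on that group is therefore constant. Béguin, Crovisier and Le Roux asked whether the same happens for Hamiltonian homeomorphisms. It does not, by [GG] and [EPP] in positive genus and by [Sey] on the sphere.

Le Roux, Seyfaddini and Viterbo [LSV] then introduced *weak conjugacy*. Two elements of $\mathcal H$ are weakly conjugate if every continuous conjugacy invariant with values in a Hausdorff space takes the same value on them. They proved that Floer barcodes are such invariants, and deduced that weak conjugacy preserves a weighted count of fixed points. Further continuous invariants were constructed in [CGHMSS]. These results give necessary conditions for weak conjugacy. Our main theorem shows that generically nothing is lost in passing from conjugacy to weak conjugacy.

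**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal R\subset\mathcal H$ such that, if $f,g\in\mathcal R$ are weakly conjugate, then $f=hgh^{-1}$ for some $h\in\mathcal G$.*

**Theorem 2.** *There is a continuous map $I:\mathcal H\to[0,1]^{\mathbb N}$, invariant under conjugation by $\mathcal G$, such that $f,g\in\mathcal R$ are conjugate in $\mathcal G$ if and only if $I(f)=I(g)$.*

In particular, conjugacy classes are relatively closed in $\mathcal R$.

Theorem 2 contrasts with the known anti-classification results. Foreman and Weiss [FW] showed that isomorphism of ergodic transformations admits no complete numerical invariants, even on a residual set. Foreman and Gorodetski [FG] ruled out complete numerical invariants for topological conjugacy of all surface diffeomorphisms.

Genericity cannot be dropped, since weakly conjugate maps may have different numbers of fixed points [LSV]. We do not treat the sphere, where Lemma 4(a) fails, and we do not prove that the conjugacy $h$ has zero flux.

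### 1.2 Floer theory and braids

Both theorems follow from one statement.

**Theorem 3.** *There are a continuous pseudo-distance $\rho$ on $\mathcal H$, with $\rho(g,hgh^{-1})=0$ for all $h\in\mathcal G$, and a dense $G_\delta$ set $\mathcal R\subset \mathcal H$, such that any $f,g\in\mathcal R$ with $\rho(f,g)=0$ are conjugate in $\mathcal G$.*

Indeed, $\rho(f,\cdot)$ is a continuous conjugacy invariant, which gives Theorem 1. For Theorem 2, take $I(f)=(\min\{1,\rho(f,F_i)\})_i$, where $(F_i)$ is a dense sequence in $\mathcal H$.

The proof has three steps. First, Floer cylinders match periodic orbits of $g$ with periodic orbits of $f$, preserving the braids they form. Second, for generic maps these braids determine the positions of the orbits, so the matching extends to a topological conjugacy. Third, an orbit which is stable in the sense of Floer theory must be surrounded by a definite amount of area. This forces the conjugacy to preserve area.

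Stability of braids under Hofer-small perturbations is due to Alves and Meiwes [AM]; see also Hutchings [Hu]. Alves, Meiwes and Sohn [AMS] use continuation maps defined by Hamiltonian $1$-forms to prove that entropy is stable under perturbations supported in small areas. Section 3 builds on these ideas, and proves the relative form of stability that we need. Section 2.3 is Handel's global shadowing [Ha]. Lemma 18 adapts the canonical position argument of Schmitt and Slaminka, as presented in [LSV, §7.3].

### Organization of the paper

Section 2 collects preliminaries. Section 3 defines $\rho$, and Section 4 defines $\mathcal R$. The conjugacy is constructed in Section 5, and Section 6 shows that it preserves area.

## 2. Preliminaries on perturbations and braids

### 2.1 Perturbations

The words *small* and *close* refer to the $C^0$ distance. We use the following known facts.

**(P1)** [EPP, §6] Let $D\subset\operatorname{int}D^+$ be closed discs. A smooth area-preserving embedding of $D^+$, sufficiently close to the inclusion, agrees on $D$ with an arbitrarily small Hamiltonian diffeomorphism supported in $\operatorname{int}D^+$.

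**(P2)** [LSV, §§4.3–4.4] There is $n=n(\Sigma)$ such that, for every $b>0$, each sufficiently small $\xi\in\mathrm{Ham}(\Sigma)$ is a product of $n$ maps, each supported in a disjoint union of discs of area at most $b$. If $\xi$ is supported in a given finite disjoint union of open discs, the factors can be supported there too.

**(P3)** [OU] Suppose two closed discs carry non-atomic measures of full support and equal mass which vanish on the boundary. Then any homeomorphism between the boundaries extends to a measure-preserving homeomorphism. One may also prescribe it on a smaller disc.

**(P4)** [LSV, §7.1] Let $\psi$ be an area-preserving homeomorphism which is supported in a disc and is smooth near a point. Then $\psi$ is a limit of area-preserving diffeomorphisms which are supported in a slightly larger disc and agree with $\psi$ on a fixed neighborhood of that point.

We also use the $C^0$ closing lemma: a periodic pseudo-orbit of distinct points with small jumps becomes an orbit after a small Hamiltonian perturbation, and the germ of its return map can be prescribed.

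### 2.2 Braids

A *braid* is a pair $(\varphi,X)$, where $\varphi$ is a homeomorphism isotopic to the identity and $X$ is a finite invariant set. An *isomorphism* $\kappa:(\varphi,X)\to(\varphi',X')$ is a homeomorphism such that $\kappa(X)=X'$ and $\kappa\varphi\kappa^{-1}$ is isotopic to $\varphi'$ rel $X'$. Nearby braids with the same number of points are isomorphic. A braid is *pseudo-Anosov* if its mapping class rel $X$ is.

**Lemma 4.**

(a) *Let $(\varphi_j,X_j)$ be pseudo-Anosov braids with $n$ points each. If $\varphi_j\to\varphi$ and $X_j\to X$, then $X$ has $n$ points.*

(b) *Let $(\varphi,X)$ and $(\varphi,P)$ be pseudo-Anosov, where $P$ is a single orbit whose period does not occur in $X$. Then $(\varphi,X\cup P)$ is pseudo-Anosov.*

(c) *Up to isotopy rel $X$, the isomorphisms from a pseudo-Anosov braid $(\varphi,X)$ to a given braid form finitely many cosets of $\langle\varphi\rangle$. If $Y\subset X$ and $(\varphi,Y)$ is pseudo-Anosov, only finitely many of them are isotopic rel $Y$ to a given map.*

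*Proof.* (a) For large $j$, small circles around the points of $X$ form a $\varphi_j$-invariant curve system rel $X_j$. A circle enclosing two or more points is essential because the genus is positive, so there is no such circle.

(b) A reducing curve is inessential rel $X$ and rel $P$. It therefore bounds a disc containing exactly one point of each set, and these two points have the same period. This is excluded. The class also has infinite order, since it does rel $X$.

(c) The centralizer of a pseudo-Anosov class contains the group it generates with finite index [McC]. For the second assertion, note that $\varphi$ has infinite order rel $Y$. ∎

### 2.3 Shadowing

Fix a Riemannian metric on $\Sigma$. Given a nonempty finite set $X$, let $\hat\Sigma$ be the metric completion of the universal cover of $\Sigma\setminus X$, and write $\operatorname{dist}$ for its distance. It has a natural map $\pi$ to the universal cover $\tilde\Sigma$ of $\Sigma$.

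Homeomorphisms preserving $X$ lift to uniformly continuous quasi-isometries of $\hat\Sigma$. If two of them are isotopic rel $X$, each lift of one is at bounded distance from a unique lift of the other. A *$K$-pseudo-orbit* of a lift $\hat\varphi$ is a sequence with $\operatorname{dist}(\hat\varphi(y_t),y_{t+1})\le K$.

**Lemma 5.** *Let $(\varphi,X)$ be pseudo-Anosov. For every $K$ there is $C$ with the following property. For every $K'$ there is $T$ such that two $K$-pseudo-orbits of $\hat\varphi$ which are $K'$-close for $|t|\le T$ are $C$-close at $t=0$.*

*Proof.* The lift $\hat\varphi$ is at bounded distance from a lift of the pseudo-Anosov representative. The transverse measures of the invariant foliations define pseudo-distances $d_u,d_s$ on $\hat\Sigma$. The representative multiplies them by $\lambda>1$ and $\lambda^{-1}$, and $d_u+d_s$ is quasi-isometric to $\operatorname{dist}$. Hence
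$$d_u(y_{t+1},z_{t+1})\ge\lambda\, d_u(y_t,z_t)-K_1,$$
with $K_1$ depending only on $K$ and the braid. This gives $d_u(y_0,z_0)\le\lambda^{-T}d_u(y_T,z_T)+K_1/(\lambda-1)$. The estimate for $d_s$ is the same, with time reversed. ∎

In particular, two bi-infinite $K$-pseudo-orbits at bounded distance are $C$-close at all times.

**Definition 6.** A periodic orbit $P$ of $\varphi$ is *$\varepsilon$-separating* if it is $\varepsilon$-dense, $(\varphi,P)$ is pseudo-Anosov, and for every $K$ there is $T$ such that
$$\operatorname{dist}(\hat\varphi^ty,\hat\varphi^tz)\le K\ \text{ for }|t|\le T\quad\Longrightarrow\quad d(\pi y,\pi z)<\varepsilon .$$

**Lemma 7.** *If $P$ is $\varepsilon$-separating for $F$, and $(g,P')$ is sufficiently close to $(F,P)$ with the same period, then $P'$ is $2\varepsilon$-separating for $g$.*

*Proof.* After a small conjugation, $P'=P$. Orbits of $\hat g$ are then $1$-pseudo-orbits of $\hat F$. Let $C$ be given by Lemma 5 for these, and let $T_0$ be given by Definition 6 for $F$ and $C+1$.

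Two $\hat g$-orbits which are $K$-close for a long enough time are $C$-close for $|t|\le T_0$. If $g$ is close to $F$, the $\hat F$-orbits of the same points are $(C+1)$-close for $|t|\le T_0$, and Definition 6 applies. ∎

## 3. A pseudo-distance via Floer theory

### 3.1 Floer data of small defect

Let $Z=\mathbb R\times\mathbb R/\mathbb Z$, with coordinates $(s,t)$, and let $Z_N$ be its $N$-fold cover. Let $H,H'$ be $1$-periodic Hamiltonians.

A *datum* from $H$ to $H'$ consists of a $1$-form $\mathsf H$ on $Z$ with values in $C^\infty(\Sigma)$, and a family $(J_z)_{z\in Z}$ of compatible complex structures. Outside a compact subcylinder, called the *body*, $J$ is independent of $s$, and $\mathsf H$ equals $H\,dt$ on the left and $H'dt$ on the right. We regard $\mathsf H$ as a Hamiltonian connection and write $\mathsf R$ for its curvature.

For $u:Z_N\to\Sigma$, set $Du=du-X_{\mathsf H}$ and $E(u)=\frac12\int|Du|^2$. The map $u$ is a *solution* if $Du$ is complex linear. On a compact subcylinder, a solution satisfies [Sei, §8]
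$$E(u)=\Delta(u)+\int\mathsf R(u),\qquad \Delta(u)=\int u^*\omega-\int_\partial u^*\mathsf H. \tag{1}$$
Here $\Delta(u)$ is the action difference of the two boundary loops.

The *strands* of $u$ are the maps $u(s,t+i)$. Their graphs are pseudo-holomorphic curves in a four-manifold, so distinct strands of solutions intersect positively. We will use the following consequence.

$(\ast)$ *Solutions which are homotopic, rel ends, to stationary cylinders over distinct periodic orbits, each run once, have pairwise disjoint strands.*

A datum has *defect at most $\varepsilon$* if, for every $N$ and every smooth $u:Z_N\to\Sigma$,
$$\int|\mathsf R(u)|\le N\varepsilon+\tfrac12E(u), \tag{2}$$
where both sides are computed over the body.

Defects add under concatenation. They are unchanged by gauge transformations and by the insertion of flat pieces, such as long necks or changes of $J$. Since $\mathrm{Ham}(\Sigma)$ is contractible, two Hamiltonians with the same mean and the same time-one map are joined by a flat datum. For the same reason, Hamiltonian fibrations over $Z$ have trivializations rel ends which are unique up to homotopy.

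**Definition 8.** An *$\varepsilon$-equivalence* between $F,F'\in\mathrm{Ham}(\Sigma)$ consists of:

- an element $k\in\mathrm{Symp}_0(\Sigma)$, and Hamiltonians $H,H'$ generating $F$ and $k^{-1}F'k$;
- data $\mathfrak D$ from $H$ to $H'$ and $\mathfrak D'$ from $H'$ to $H$, of defect at most $\varepsilon$, such that both concatenations can be deformed to the trivial datum through data of defect at most $2\varepsilon$.

An *$\varepsilon$-equivalence of braids* $(F,X)$ and $(F',X')$ includes, in addition, a period-preserving bijection between the orbits in $X$ and those in $k^{-1}(X')$. For each matched pair, it includes solutions of $\mathfrak D$ and $\mathfrak D'$ which are stationary near the ends and join one orbit to the other and back. Their concatenation must be homotopic to the stationary cylinder.

By $(\ast)$, these solutions trace an isotopy of braids. So an equivalence of braids *induces* an isomorphism $\kappa:(F,X)\to(F',X')$, which is isotopic to the identity in $\Sigma$.

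The notion is symmetric, and either side may be conjugated by $\mathrm{Symp}_0(\Sigma)$. Equivalences compose, and their constants add. Passing to $Z_N$ turns an $\varepsilon$-equivalence into an $N\varepsilon$-equivalence of the $N$-th iterates.

### 3.2 Continuity

**Lemma 9.** *There is a universal constant $C_0$ with the following property. Let $\psi$ be supported in a disjoint union $S$ of discs of area at most $b$. Suppose that $S$ lies in an open set $U$ and fills less than a third of each component of $U$. Then, for every braid $(F,X)$ with $F\in\mathrm{Ham}(\Sigma)$ and $X\cap U=\emptyset$, there is a $C_0b$-equivalence between $(F,X)$ and $(F\psi,X)$ inducing the identity.*

*Proof.* Enlarge the discs to disjoint discs in $U$ of more than twice the area, and displace each inside its enlargement. This gives a Hamiltonian $V(\theta)$, supported in $U$ and in times $\theta\in(0,\frac12)$, whose time-one map displaces $S$ and which satisfies $2\int\max|V|\,d\theta\le C_0b$. Let $W(\theta)$ generate $\psi$, with support in $S$ and in times $\theta\in(\frac12,1)$.

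On the cylinder $[0,r+2]\times\mathbb R/\mathbb Z$, with coordinates $(\sigma,\theta)$, consider a connection $K_\sigma\,d\theta$ as follows.

- On the first unit interval, $K_\sigma$ passes from $0$ to $V$.
- On the middle interval, it passes from $V$ to $V+W$ at speed $O(1/r)$.
- On the last unit interval, it passes from $V+W$ to $W$.

Close the end $\sigma=0$ by a disc carrying the trivial connection. We obtain a connection over a disc, with boundary holonomy $\psi$.

The two unit intervals contribute at most $C_0b$ to $\int|\mathsf R(u)|$. In the middle, the curvature is $O(1/r)$. It vanishes along the loop $u(\sigma,\cdot)$ unless that loop meets $S$ at a time in $(\frac12,1)$. The holonomy based at such a time displaces $S$, so in that case
$$\int|\partial_\theta u-X_{K_\sigma}|^2d\theta\ge\eta,$$
with $\eta>0$ independent of $\sigma$ and $r$. The middle part thus contributes at most $O(1/r\eta)\,E(u)$. So (2) holds for large $r$.

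Glue this disc into a flat connection over $Z$ minus a disc, with holonomies $F$, $\psi$ and $F\psi$. This defines $\mathfrak D$. Define $\mathfrak D'$ in the same way from $F\psi$ and the inverse isotopy.

Replacing the isotopy by its initial segments deforms either concatenation to one with $W=0$, and one value of $r$ works throughout. We then scale $V$ to zero. The points of $X$ define horizontal sections at every stage, and these are the required solutions. ∎

Splitting each factor in (P2) into four factors of small total area gives the following.

**Corollary 10.** *For every $\varepsilon>0$ and every sufficiently small $\xi\in\mathrm{Ham}(\Sigma)$, the maps $F$ and $F\xi$ are $\varepsilon$-equivalent for all $F$. If $\xi$ is supported in a given finite disjoint union $U$ of discs, then $(F,X)$ and $(F\xi,X)$ are $\varepsilon$-equivalent, via the identity, whenever $X\cap U=\emptyset$.*

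Let $\rho(F,F')$ be the infimum of the $\varepsilon$ for which $F$ and $F'$ are $\varepsilon$-equivalent. This is a pseudo-distance. By Corollary 10 it extends continuously to $\mathcal H$. Since $\mathrm{Symp}_0(\Sigma)$ is dense in $\mathcal G$, we have $\rho(g,hgh^{-1})=0$ for all $h\in\mathcal G$.

### 3.3 Stability of islands

An *island* of period $N$ and area $a$ for $F$ is a cycle of $N$ disjoint closed discs, whose return map is symplectically conjugate to the half-turn of a round disc of area $a$. Its *center* is a nondegenerate orbit of period $N$.

**Lemma 11.** *Consider an $\varepsilon$-equivalence between $F$ and $F'$, and an island of $F$ with $a>8N\varepsilon$. Choose $J$ at the ends to be standard on the island. For every neck length, the concatenation of $\mathfrak D$ and $\mathfrak D'$ has a solution on $Z_N$ which is asymptotic to the center at both ends, is homotopic to the stationary cylinder, and has energy at most $4N\varepsilon$.*

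*Proof.* Transport the standard complex structure along the island by the flow of $H$. Inside the resulting tube, Floer's equation for $H$ becomes the Cauchy–Riemann equation for a function $w$ with $w(s,t+N)=-w(s,t)$.

Consider a non-stationary trajectory of finite energy which is asymptotic to the center at one end. At its other end, it has slices converging to the center or to an orbit outside the tube. So the holomorphic function $w^2$ has positive degree over the punctured disc, and the energy is at least $a/2$.

Now deform the concatenation to the trivial datum, as in Definition 8. By (1) and (2), solutions in the given homotopy class satisfy $E\le2N\varepsilon+E/2$. Hence $E\le4N\varepsilon<a/2$, and no trajectory can break off at either end. There is no bubbling because $\pi_2(\Sigma)=0$. The parametrized space of solutions is therefore compact.

The problem has index zero. For the trivial datum, its only solution is the stationary one, which is regular. The usual cobordism argument gives a solution for small generic perturbations of the data, and compactness removes the perturbation. ∎

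**Proposition 12.** *Let an $\varepsilon$-equivalence between $(F,X)$ and $(F',X')$ induce $\kappa$.*

(a) *Suppose $F$ has an island disjoint from $X$, with $a>8N\varepsilon$ and center $P$, and that $(F,X\cup P)$ is pseudo-Anosov. Then, for some orbit $P'$ of $F'$, there is a $2\varepsilon$-equivalence between $(F,X\cup P)$ and $(F',X'\cup P')$. The induced map is isotopic to $\kappa$ rel $X$.*

(b) *Suppose $F$ has two disjoint islands of period $1$ and area $a>8\varepsilon$, disjoint from $X$, with centers $x,y$. Suppose $X'$ contains no fixed point of $F'$. Then $F'$ has fixed points $x',y'$ with the following properties.*

- *There is an isomorphism $(F,X\cup\{x\})\to(F',X'\cup\{x'\})$ isotopic to $\kappa$ rel $X$, and likewise for $y$.*
- *If $x'\ne y'$, then $(F,\{x,y\})$ and $(F',\{x',y'\})$ are isomorphic.*
- *If $x'=y'$, some cylinder joining the orbits of $x$ and $y$ has $|\Delta|\le14\varepsilon$.*

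*Proof.* We may take $k=\mathrm{Id}$. Apply Lemma 11 and let the neck length tend to infinity. The energy is bounded, so on suitable long subcylinders of the neck the solutions converge smoothly to stationary cylinders over orbits of $F'$. By $(\ast)$, their strands avoid one another and the solutions attached to $X$. Slices in these subcylinders therefore form braids isotopic to the initial one.

In case (a), Lemma 4(a) shows that the limiting orbit $P'$ has exact period $N$ and avoids $X'$. Cut off the solution so that it becomes stationary near both ends and in the middle of the chosen subcylinder. A $C^\infty$-small change of $\mathsf H$, supported near $P$ and $P'$ in flat parts of the cylinder, makes it a solution again. This increases the defect by an arbitrarily small amount. Splitting the cylinder in the middle gives the required equivalence.

In case (b), let $x',y'$ be the limiting orbits. The first two assertions follow from the isotopy of braids. By (1) and (2), the part of each solution which precedes the chosen slice has $|\Delta|\le4\varepsilon+\varepsilon+2\varepsilon$. This gives the third assertion. ∎

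## 4. Generic properties

The set $\mathcal R$ will consist of the maps satisfying Propositions 13, 14 and 16.

### 4.1 Islands

**Proposition 13.** *A generic $g$ has the following property. Let $P$ be an orbit of period $N$, let $U$ be a neighborhood of $P$, and let $\eta>0$. There are $a>0$ and $0<\varepsilon<\min\{\eta,a/16N\}$ such that every $g'\in\mathrm{Ham}(\Sigma)$ close to $g$ admits a map $\xi$, supported in $U$, for which:*

- *$g'\xi$ has an island of period $N$ and area $a$, following $P$ inside $U$;*
- *$(g',X)$ and $(g'\xi,X)$ are $\varepsilon$-equivalent, via the identity, whenever $X\cap U=\emptyset$.*

*Proof.* Fix a rational $\eta$ and disjoint discs $U_1,\dots,U_N$ from a countable basis. Consider the set of $g$ for which either the conclusion holds with an island in these discs, or no map near $g$ has an $N$-periodic orbit visiting them in order. This set is open.

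If the second alternative fails for $g$, the closing lemma gives an arbitrarily close smooth map $F$ with an island in these discs. By (P1) and Corollary 10, all maps near $F$ satisfy the first alternative. So the set is dense. Intersect over the countably many choices. ∎

### 4.2 Separating orbits

**Proposition 14.** *A generic $g$ has an $\varepsilon$-separating orbit for every $\varepsilon>0$.*

*Proof.* A nondegenerate orbit persists under $C^0$ perturbation. By Lemma 7, it suffices to approximate any $F_*\in\mathrm{Ham}(\Sigma)$ by a map with a nondegenerate $\varepsilon$-separating orbit.

*The construction.* Take a very fine triangulation. Since $F_*$ preserves area, it is chain transitive. So there is a periodic pseudo-orbit with small jumps, made of distinct points in the interiors of the edges, which meets every edge. Subdivide the edges so that each carries exactly one of these points.

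Perturb $F_*$ to a map $F_1$ which cyclically permutes tiny discs centered at the points. In each disc, mark two points of the edge, one on each side of the center. Arrange that the marked points form a single nondegenerate orbit $P$.

Let $A$ be the union of the boundaries of these discs, so that $F_1(A)=A$. Around each vertex, take a thin star-shaped disc which contains the nearest marked point on each adjacent edge. These discs can be chosen disjoint; let $B$ be the union of their boundaries.

The components of $\Sigma\setminus(A\cup B)$ are small discs. The two-sided ones contain one marked point each, and the others contain none. Thus $A$ and $B$ are in minimal position and fill $\Sigma\setminus P$.

Let $\tau_A,\tau_B$ be area-preserving Dehn twists in thin annuli around $A$ and $B$, and put
$$F=F_1\tau_A^m\tau_B^m .$$
Each twist is supported in disjoint small discs, so $F$ is Hamiltonian and close to $F_*$ for every $m$. We show that $P$ is $\varepsilon$-separating for large $m$. Below, $c$ denotes constants independent of $m$.

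*A twisting inequality.* For a pair $\zeta=(y,z)$ of points of $\hat\Sigma$, let $i_A(\zeta)$ and $i_B(\zeta)$ be the numbers of lifts of $A$ and of $B$ which separate it. A point lying on a lift is assigned to the side of the small disc.

Two lifts cross at most once, so $y$ and $z$ are joined by a chain of $i_A+i_B+1$ complementary cells. Hence $i_A+i_B+1$ is comparable to $\operatorname{dist}(y,z)+1$. Moreover, $d(\pi y,\pi z)\ge\varepsilon$ implies $\max(i_A,i_B)\ge3$. We claim that
$$i_B(\tau_A^m\zeta)+i_B(\zeta)\ge(m-c)\,(i_A(\zeta)-2), \tag{3}$$
and that the same holds with $A$ and $B$ exchanged.

Order the lifts of $A$ which separate $\zeta$, and let $\alpha$ be one of them other than the first and the last. The lifts of $B$ crossing $\alpha$ form a sequence indexed by $\mathbb Z$. They define an integer height function on $\hat\Sigma$.

At most $c$ of them cross any other given lift $\alpha'$ of $A$. To see this, realize $A$ and $B$ by hyperbolic geodesics: distinct lifts then have uniformly bounded projections to one another. So the height varies by at most $c$ on the set formed by the annulus around $\alpha'$ and the half-plane behind it.

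Take the lift of $\tau_A^m$ which is the identity next to the annulus around $\alpha$, on the side of $y$. It changes the height of $y$ by at most $c$, and that of $z$ by at least $m-c$. Thus $\alpha$ accounts for at least $m-2c$ separating lifts on the left of (3). At most $4c$ of these cross another separating lift of $A$, because they would cross a neighbor of $\alpha$ in the ordering. Summing over $\alpha$ proves (3), with a new value of $c$.

*Growth.* Put $u_{2t}=i_B(\hat F^t\zeta)$ and $u_{2t-1}=i_A(\hat F^t\zeta)$. Each twist preserves its own counting function. The map $F_1$ preserves $i_A$ and is a quasi-isometry. So (3) gives
$$u_{2t+1}+u_{2t-1}\ge(m-c)(u_{2t}-2),$$
$$c\,(u_{2t+2}+u_{2t+1}+1)+u_{2t}\ge(m-c)(u_{2t+1}-2).$$
For large $m$, it follows that $u_n\ge3$ implies $\max(u_{n-1},u_{n+1})\ge2u_n$. If $d(\pi y,\pi z)\ge\varepsilon$, the sequence $(u_n)$ therefore reaches $2^T$ at some index with $|n|\le T+1$. This is the implication required in Definition 6.

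Finally, let $\zeta$ be an essential simple closed curve, and let $i_A,i_B$ denote geometric intersection numbers. The same inequalities hold without the additive constants [FM, Proposition 3.4]. Since $A$ and $B$ fill, $(u_n)$ is not zero, so it is unbounded. No curve is periodic, and $(F,P)$ is pseudo-Anosov. ∎

### 4.3 Towers

We need the following version of Lax's approximation theorem.

**Lemma 15.** *Let $F_*\in\mathrm{Ham}(\Sigma)$ and $\eta,\delta>0$. For every large $N$, there are a partition of $\Sigma$ into $N$ cells of area $1/N$ and diameter less than $\delta$, and a map $F_1\in\mathrm{Ham}(\Sigma)$ which is $\delta$-close to $F_*$, with the following property. The map $F_1$ cyclically permutes $N$ discs, one in each cell, of area at least $(1-2\eta)/N$, and $F_1^N$ is the identity on them.*

*Proof.* Cut $\Sigma$ open to a polygon, identify it with a square by (P3), and use rectangular cells. By the cyclic form of Lax's theorem [AP], one can choose a point in each cell so as to form a periodic pseudo-orbit with small jumps. Close it up, with return map the identity on tiny discs $D_i$.

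The rotation vector $v$ of this orbit is small, because the orbit is equidistributed and $F_*$ is Hamiltonian. Compose with a small symplectomorphism, equal to the identity near the orbit, so that the mean rotation vector of $\mu$ becomes $-(1-\eta)v/\eta$. Shrink the $D_i$ if necessary.

The resulting map preserves $\mu_1=\eta\mu+(1-\eta)\mu_D$, where $\mu_D$ is normalized area on $\bigcup D_i$. Its mean rotation vector for $\mu_1$ is zero. Each cell has $\mu_1$-mass $1/N$. So (P3) gives a homeomorphism which preserves each cell, is smooth on the $D_i$, and sends $\mu_1$ to $\mu$. Conjugating by it gives an element of $\mathcal H$ [Fa]. Approximate this element by a Hamiltonian diffeomorphism, and restore it on slightly smaller discs by (P1). ∎

Let $L(x_1,x_2)=(2x_1,x_2/2)$. A *box* is a closed disc in $\Sigma$ with a topological identification with $[-10,10]^2$. Its *center* is the origin and its *core* is $(-\frac14,\frac14)^2$. A homeomorphism is a *saddle* on the box if it has no fixed point in the box outside the core, and is within distance less than $1/100$ of $L$ or of $-L$ on $[-4,4]^2$ minus the core.

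**Proposition 16.** *There is $c_0>0$ such that a generic $g$ is ergodic and has the following property. For arbitrarily small $\delta$ and arbitrarily large primes $N$, there is a finite family of disjoint boxes satisfying:*

**(T1)** *The map $g^N$ is a saddle on each box. Any fixed point of $g^N$ outside the boxes has a $g$-orbit of diameter less than $\delta$.*

**(T2)** *For each box $Q$, the sets $g^t(Q)$, $0\le t<N$, are disjoint. There is an $N$-periodic sequence $(p_t)$ such that $g^t(Q)$ lies within $3\delta$ of $p_t$ for $0\le t\le2N$.*

**(T3)** *For each $g'\in\mathrm{Ham}(\Sigma)$ close to $g$, there is a $\delta$-small map $\xi$, supported in one box, such that $G=g'^N\xi$ has two disjoint islands of period $1$ and area $c_0/N$ in that box, with centers $x,y$. Moreover:*

- *$(g'^N,X)$ and $(G,X)$ are $(c_0/100N)$-equivalent, via the identity, whenever $X$ avoids the box;*
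- *the action difference of $x$ and $y$ is at distance at least $1/4$ from $\mathbb Z$;*
- *the $g'$-orbit segments of length $N$ starting at $\xi(x)$ and $\xi(y)$ each have one point in every cell of a partition as in Lemma 15.*

**(T4)** *Suppose $\Theta$ is close to $g^N$ outside the squares $[-2,2]^2$ of the boxes, and $x',y'$ are fixed points of $\Theta$ in two different such squares. Then $(\Theta,\{x',y'\})$ is not isomorphic to $(G,\{x,y\})$.*

*Proof.* For a continuous function $\chi$ and $\delta>0$, consider the set of maps for which some Birkhoff average of $\chi$ is $\delta$-close to $\int\chi\,d\mu$ in $L^1$. It is open, and it is dense by Lemma 15. So ergodicity is generic. For the other properties, we construct a dense set of maps $F$, each having a neighborhood on which they hold.

*The boxes.* Start with $F_1$ from Lemma 15, with $\eta=1/4$ and $N$ prime. In one of its discs, insert a rescaled copy of a fixed compactly supported Hamiltonian diffeomorphism which equals $L$ on a box $Q_0$. Call $Q_0$ and its first $N-1$ images the special boxes.

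Perturb outside the special boxes so that all fixed points of the $N$-th iterate become nondegenerate. The set of matrices in $SL_2(\mathbb R)$ with trace less than $2$ is connected. So local modifications turn each elliptic orbit of period $N$ into a hyperbolic one, without creating new orbits of that period.

Call the result $F_0$. Put a tiny box around each remaining point of exact period $N$, in coordinates where $F_0^N=\pm L$.

*The islands.* Let $F=F_0\psi_0$, where $\psi_0$ is supported in the square $(-\frac18,\frac18)^2$ of $Q_0$. Then $F^N=F_0^N$ outside the cores of the special boxes.

Choose $\psi_0$ so that $L\psi_0$ preserves a disc containing two islands of period $1$. Their shape is fixed up to rescaling, so their area is $c_0/N$ with $c_0$ universal. Insert $\ell$ Dehn twists along a curve enclosing both islands. Then twist in a collar around one island so that the action difference of the centers becomes $1/2$.

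The braid $(F^N,\{x,y\})$ has a given isomorphism type for only finitely many $\ell$, because twisting numbers along canonical reducing curves are conjugacy invariants. Choose $\ell$ so that it differs from the finitely many braids $(F_0^N,\{p,q\})$, where $p,q$ are centers of distinct boxes.

*The neighborhood.* Properties (T1) and (T2) hold near $F$. Using (P1), choose $\xi$ so that $G=F^N$ on the islands. Corollary 10 then gives the equivalence in (T3). The map $F^{-N}G$ is small and is the identity on the islands. Its flux through an arc joining them is therefore small [Fa], so the action difference stays close to $1/2$.

Finally, $(G,\{x,y\})$ is isomorphic to $(F^N,\{x,y\})$. By the Alexander trick, each braid $(\Theta,\{x',y'\})$ in (T4) is isomorphic to some $(F_0^N,\{p,q\})$. This proves (T4). ∎

## 5. Construction of the conjugacy

For the rest of the paper, fix $f,g\in\mathcal R$ with $\rho(f,g)=0$.

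We say that $\kappa$ *links* $(g,X)$ to $(f,X')$ if the following holds. There are Hamiltonian diffeomorphisms $g_j\to g$ and $f_j\to f$, preserving $X$ and $X'$, and $\varepsilon_j$-equivalences between $(g_j,X)$ and $(f_j,X')$ with $\varepsilon_j\to0$, all of which induce the class of $\kappa$ rel $X$.

In that case $\kappa$ is an isomorphism of braids. By hypothesis, the identity links $(g,\emptyset)$ to $(f,\emptyset)$.

**Lemma 17.** *Suppose $\kappa$ links $(g,X)$ to $(f,X')$, where $X$ is empty or $(g,X)$ is pseudo-Anosov. Let $P$ be a periodic orbit of $g$, disjoint from $X$, such that $(g,X\cup P)$ is pseudo-Anosov. Then, for some orbit $P'$ of $f$, there is a map which links $(g,X\cup P)$ to $(f,X'\cup P')$ and is isotopic to $\kappa$ rel $X$.*

*Proof.* Apply Proposition 13 with $U$ shrinking to $P$ and $\eta\to0$. For each such choice, take $j$ so large that $\varepsilon_j<a/16N$ and $g_j$ lies in the neighborhood given by the proposition.

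Replace $g_j$ by $g_j\xi$, and apply Proposition 12(a). After reindexing, we get new sequences $g_j\to g$ and $f_j\to f$, orbits $P_j\to P$ and $P'_j$, and equivalences between $(g_j,X\cup P_j)$ and $(f_j,X'\cup P'_j)$ whose constants tend to zero.

Pass to a subsequence along which $P_j'$ converges to a set $P'$. By Lemma 4(a), no points collide. After small conjugations, we may assume $P_j=P$ and $P'_j=P'$.

If $X\ne\emptyset$, the induced isomorphisms lie in finitely many isotopy classes, by Lemma 4(c). If $X=\emptyset$, the same is true after conjugating the $j$-th equivalence by a suitable power of $g_j$. A further subsequence makes the class constant. ∎

Apply Lemma 17 alternately to $g$ and to $f$, each time adding an $\varepsilon$-separating orbit with $\varepsilon\to0$. The periods of these orbits tend to infinity. So we may choose them increasing, and Lemma 4(b) shows that the hypothesis of Lemma 17 holds at each step.

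We obtain increasing finite sets $X_n,X'_n$ with dense unions and without fixed points. We also obtain maps $\kappa_n$ linking $(g,X_n)$ to $(f,X_n')$, with $\kappa_{n+1}$ isotopic to $\kappa_n$ rel $X_n$. Define $h$ on $\bigcup X_n$ by $h=\kappa_n$ on $X_n$. Then $hg=fh$ on this set. Lifting the isotopies defines a lift $\tilde h$ which commutes with the deck group of $\tilde\Sigma$.

**Claim.** *The map $h$ extends to a homeomorphism isotopic to the identity.*

*Proof.* Given $\varepsilon>0$, choose $n$ such that $X_n$ contains an $\varepsilon$-separating orbit $P$ of $g$. Work in the space $\hat\Sigma$ associated with $P$. The map $f_*=\kappa_n^{-1}f\kappa_n$ is isotopic to $g$ rel $P$. Take lifts $\hat f_*$ and $\hat g$ at bounded distance from each other.

For $l\ge n$, lift $\kappa_n^{-1}\kappa_l$ at bounded distance from the identity. These lifts are compatible over the sets $X_l$. They define a bijection $\hat k$ between dense subsets of $\hat\Sigma$, satisfying $\hat k\hat g=\hat f_*\hat k$.

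Let $y$ lie over $X_l$. The sequences $(\hat g^ty)$ and $(\hat f_*^t\hat ky)$ are at bounded distance. Both are $K$-pseudo-orbits of $\hat g$, with $K$ independent of $l$. By Lemma 5,
$$\operatorname{dist}(\hat g^ty,\hat f_*^t\hat ky)\le C\quad\text{for all }t, \tag{4}$$
with $C$ independent of $y$ and $l$.

If $\hat ky$ and $\hat kz$ are sufficiently close, their $\hat f_*$-orbits stay within distance $1$ for a long time. By (4), the $\hat g$-orbits of $y$ and $z$ stay within $2C+1$ for that time. Definition 6 gives $d(\pi y,\pi z)<\varepsilon$.

Thus $\tilde h^{-1}$ is uniformly continuous, and by symmetry so is $\tilde h$. They extend to inverse homeomorphisms commuting with the deck group. Hence $h$ is a homeomorphism which is homotopic, and therefore isotopic, to the identity. ∎

We have $f=hgh^{-1}$. We record one more consequence of (4), Definition 6 and density. With the notation of the proof, for every $K$ there is $T$ such that
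$$\operatorname{dist}(\hat g^tz,\hat f_*^tw)\le K\ \text{ for }|t|\le T\quad\Longrightarrow\quad d\big(z,\,h^{-1}\kappa_n(w)\big)\le\varepsilon . \tag{5}$$
On the right, $z$ and $w$ stand for their images in $\Sigma$.

## 6. The conjugacy preserves area

To finish the proof of Theorem 3, we must show that $h$ preserves $\mu$. We will use the following lemma, whose proof is postponed to the end of the section.

**Lemma 18.** *Let $\varphi$ be an area-preserving diffeomorphism which is a saddle on a box $Q$. There is a Hamiltonian diffeomorphism $\psi$, supported in the square $[-2,2]^2$ of $Q$, such that $\varphi\psi$ has exactly one fixed point in $Q$.*

### 6.1 End of the proof of Theorem 3

Let $\nu=h^*\mu$. This measure is $g$-invariant, and it is ergodic because $f$ is. Suppose $\nu\ne\mu$, and choose a continuous function $\chi$ with
$$\int\chi\,d\mu=0,\qquad\int\chi\,d\nu\le-1 .$$
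By the ergodic theorem, the sets
$$S_N=\Big\{z:\ \tfrac1N\textstyle\sum_{t<N}\chi(g^tz)\ge-\tfrac12\Big\}$$
satisfy $\nu(S_N)\to0$.

Take $\varepsilon$ small compared with the diameter of $\Sigma$, and such that $\chi$ varies by less than $1/20$ on balls of radius $4\varepsilon$. Fix $n$ as in (5). Write $X=X_n$, $X'=X'_n$ and $\kappa=\kappa_n$, and let $g_j,f_j$ be the corresponding sequences.

Apply Proposition 16 to $g$, with $\delta$ small and $N$ larger than all periods in $X$. By (T2), the boxes avoid $X$. Since $N$ is prime, $X'$ contains no fixed point of $f_j^N$. Below, $j$ is taken large after $N$ has been fixed.

**Step 1: a cheap modification of $f_j^N$.** Call a box *typical* if the average of $\chi$ over its sequence $(p_t)$ is at least $-1/4$. For a typical box $Q$, property (T2) shows that the sets $g^t(Q)$, $0\le t<N$, are disjoint and contained in $S_N$. Hence
$$\mu(h(Q))=\nu(Q)\le\nu(S_N)/N .$$
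Moreover, the images of all typical boxes have total area at most $\nu(S_N)$.

The map $f_j^N$ is a saddle on each $h(Q)$. Apply Lemma 18 in the image of every typical box, and let $\psi$ be the product of the resulting maps. By Lemma 9, with $U=\Sigma\setminus X'$, the braids $(f_j^N,X')$ and $(f_j^N\psi,X')$ are $O(\nu(S_N)/N)$-equivalent.

Let $G=g_j^N\xi$ be given by (T3). Composing equivalences, we obtain an $\varepsilon'$-equivalence between $(G,X)$ and $(f_j^N\psi,X')$ which induces $\kappa$, where
$$\varepsilon'\le\frac{c_0}{100N}+N\varepsilon_j+O\Big(\frac{\nu(S_N)}N\Big)<\frac{c_0}{8N}.$$
So Proposition 12(b) applies to the two islands of $G$. It gives fixed points $x',y'$ of $f_j^N\psi$.

**Step 2: both $x'$ and $y'$ lie in images of typical boxes.** Suppose this fails for $x'$. Then $\psi$ is the identity near $x'$, so $x'$ is a fixed point of $f_j^N$.

Lift the following two periodic sequences to $\hat\Sigma$:

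- the $g_j$-orbit segment from $\xi(x)$ to $x$, repeated periodically;
- the sequence $\kappa^{-1}f_j^t(x')$.

They give pseudo-orbits $(z_t)$ and $(w_t)$ of $\hat g$, with a constant independent of $N$ and $j$. The braids $(G,X\cup\{x\})$ and $(f_j^N\psi,X'\cup\{x'\})$ are isomorphic by a map isotopic to $\kappa$ rel $X$. We can therefore choose the lifts so that, for each $t$, one deck transformation takes $z_t$ to $z_{t+N}$ and $w_t$ to $w_{t+N}$.

The distance between $z_t$ and $w_t$ is then periodic. By Lemma 5, it is bounded by a constant independent of $N$ and $j$. Over any fixed time window, $(z_t)$ and $(w_t)$ are close to true orbits of $\hat g$ and $\hat f_*$, provided $\delta$ is small and $j$ is large. So (5) gives
$$d\big(z_t,\,h^{-1}f_j^t(x')\big)\le\varepsilon\quad\text{for all }t .$$

By (T3), the points $z_0,\dots,z_{N-1}$ are equidistributed for $\mu$. The orbit of $h^{-1}(x')$ thus has large diameter, so (T1) puts this point in a box. The average of $\chi$ along its orbit is close to $0$, so by (T2) that box is typical. This is a contradiction. The same argument applies to $y'$.

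**Step 3: conclusion.** If $x'$ and $y'$ lie in images of different boxes, then $(G,\{x,y\})$ is isomorphic to $(f_j^N\psi,\{x',y'\})$. This contradicts (T4), applied to $\Theta=h^{-1}f_j^N\psi h$.

If they lie in the image of the same box, then $x'=y'$ by Lemma 18. Some cylinder between the orbits of $x$ and $y$ then has $|\Delta|\le14\varepsilon'<1/4$. The areas of two cylinders with the same ends differ by an integer, so this contradicts (T3).

Hence $\nu=\mu$ and $h\in\mathcal G$. This proves Theorem 3, and with it Theorems 1 and 2. ∎

### 6.2 Proof of Lemma 18

We may assume that the segments used below have measure zero, by moving them slightly if necessary. Let $V=[-\frac12,\frac12]\times[-1,1]$; it contains the core.

Consider the images under $\varphi$ of the two segments $x_1=\pm\frac12$, $|x_2|\le3$. Follow each of them outward from its midpoint, in both directions, until it first meets $|x_2|=1$. These two arcs, together with two segments of the lines $x_2=\pm1$, bound a disc $D\subset(-2,2)^2$.

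The disc $V$ is a vertical band in $D$, and $\varphi(V)$ is a horizontal band in $D$ joining its two sides. The two components $D_\pm$ of $D\setminus V$ are mapped outside the interior of $D$.

We choose an area-preserving identification of $D$ with a rectangle, as follows.

1. Parametrize $\partial D$ so that the top and bottom edges of $V$ lie over the same horizontal interval. Choose this interval so that the vertical rectangle $V'$ over it leaves the areas of $D_-$ and $D_+$ on its two sides. Then $V'$ has the same area as $V$.
2. Send $\varphi(V)$ to a horizontal band of the rectangle, with the correct areas above and below it. Parametrize its top and bottom edges so that $\varphi$ is affine on the top and bottom edges of $V'$.
3. Extend over the three horizontal bands by (P3).

Now define a new map on $D$ which agrees with $\varphi$ on $\partial D$. On $V'$, let it be the affine map onto the middle band determined by these boundary values. On the two remaining rectangles, use (P3) to extend it to area-preserving homeomorphisms onto the closures of $\varphi(D_\pm)$.

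The affine map is hyperbolic and has exactly one fixed point. The other two pieces have none, since their interiors are mapped outside $D$. We may take the identification to be smooth near this fixed point.

The new map has the form $\varphi\psi$, where $\psi$ is supported in $D$ and is smooth near the fixed point. By (P4), we can replace $\psi$ by a nearby area-preserving diffeomorphism without creating fixed points. Being supported in a disc, it is Hamiltonian. ∎
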